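\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\H{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\cK{\mathcal{K}}
\def\cD{\mathcal{D}}
\def\II{\mathrm{II}}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[The curvature threshold for almost smooth spheres]{The curvature threshold for quasiconformal parametrizability of almost smooth spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge3$ we construct an Ahlfors $n$-regular, linearly locally contractible $n$-sphere in $\R^{n+1}$ which is smooth away from a point $x_0$ and is not quasiconformal to $\S^n$, although its second fundamental form satisfies $|\II|\le C|x-x_0|^{-1}$ and $\int|\II|^n$ diverges as slowly as we please. We prove that both bounds are optimal. The proof of optimality also shows that chord-arc surfaces with small constant have quasisymmetric parametrizations in every dimension and codimension, and it answers a question of David and Vellis on the critical Menger energy.
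\end{abstract}

\maketitle

\section{Introduction}

A metric on the $n$-sphere belongs to the \emph{quasiconformal gauge} of $\S^n$ if the resulting metric space can be mapped quasiconformally onto the round sphere. We are concerned with how close to smooth a metric can be and still lie outside this gauge.

In low dimensions there are metric criteria for parametrizability. Tukia and V\"ais\"al\"a \cite{TV} characterized the quasisymmetric circles, and Bonk and Kleiner \cite{BK} proved that Ahlfors $2$-regular, linearly locally contractible (LLC) $2$-spheres are quasisymmetric to $\S^2$. Examples of Semmes \cite{S2} and of Heinonen and Wu \cite{HW} show that the latter theorem fails for $n\ge3$. Pankka and Vellis \cite[Theorem 1.1]{PV} found, for each $n\ge3$, a counterexample whose metric is Riemannian outside a single point. David and Vellis \cite[Theorem 1.9]{DV} recently adapted it to have finite Menger energy for all subcritical exponents.

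We call a set $\Sigma\subset\R^N$ an \emph{almost smooth sphere} if there is a homeomorphism $\S^n\to\Sigma$ which is a smooth embedding outside one point. The image $x_0$ of this point is the \emph{singular point}, and $\II$ is the second fundamental form of $\Sigma\setminus\{x_0\}$. The sphere of Pankka and Vellis contains families of $2^j$ congruent non-flat pieces for every $j$, so its curvature is not even in weak $L^n$. We strengthen their theorem as follows.

\begin{thm}\label{thm:point}
Let $n\ge3$ and let $\vartheta$ be a positive function with $\vartheta(r)\to\infty$ as $r\to0$. There exists an Ahlfors $n$-regular and LLC almost smooth sphere $\Sigma\subset\R^{n+1}$ such that
\begin{itemize}
\item[(i)] $|\II(x)|\le C|x-x_0|^{-1}$ for all $x\ne x_0$;
\item[(ii)] $\int_{\Sigma\setminus B(x_0,r)}|\II|^n\,d\H^n\le\vartheta(r)$ for all small $r$;
\item[(iii)] no neighborhood of $x_0$ embeds quasiconformally into $\S^n$.
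\end{itemize}
The length metric $d$ of $\Sigma$ is the completion of the Riemannian distance of $\Sigma\setminus\{x_0\}$, and it is comparable to the Euclidean distance.
\end{thm}

Thus $(\Sigma,d)$ has all the properties in \cite[Theorem 1.1]{PV}. In addition, by the Gauss equation, its curvature tensor is $O(d(\cdot,x_0)^{-2})$ and $\int|\mathrm{Rm}|^{n/2}$ diverges at most at an arbitrarily prescribed rate. The next theorem shows that neither (i) nor (ii) can be improved, in any codimension.

\begin{thm}\label{thm:sharp}
Let $n\ge3$ and let $\Sigma\subset\R^N$ be an Ahlfors $n$-regular and LLC almost smooth sphere. If
\begin{equation}\label{eq:weak}
\lambda^n\,\H^n(\{|\II|>\lambda\})\to0\qquad\text{as }\lambda\to\infty,
\end{equation}
then $\Sigma$ is quasisymmetric to $\S^n$. In particular this holds if $\int|\II|^n<\infty$, or if $|\II(x)|=o(|x-x_0|^{-1})$.
\end{thm}

One may also ask for a counterexample which is almost Euclidean at all locations and scales. The relevant class was introduced by Semmes \cite{S1}. Up to a change of constants it can be described as follows (see \cite{J}): a closed set $\Sigma\subset\R^N$ is a \emph{chord-arc surface with constant $\e$} if, for all $x\in\Sigma$ and $r>0$, it is $\e$-Reifenberg flat in $B(x,r)$ and $\H^n(\Sigma\cap B(x,r))$ is at most $1+\e$ times the volume of an $n$-disk of radius $r$. Semmes obtained quasisymmetric parametrizations of these surfaces for $n=2$, and H\"older and Sobolev parametrizations for all $n$. To our knowledge the quasisymmetric problem has been open for $n\ge3$. We show that there is no counterexample of this kind. Write
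\[
\eta_s(t)=(1+s)\max\{t^{1-s},t^{1+s}\}.
\]

\begin{thm}\label{thm:cassc}
For $2\le n<N$ and $s\in(0,1)$ there exists $\e>0$ such that every $n$-dimensional chord-arc surface in $\R^N$ with constant $\e$ admits an $\eta_s$-quasisymmetric homeomorphism onto $\R^n$.
\end{thm}

Flatness alone is not enough, as the product of a flat snowflake and a line shows \cite{V}. Toro \cite{T} and David and Toro \cite{DT} obtain bilipschitz maps when a square function of the flatness is bounded. In Theorem \ref{thm:cassc} this function only satisfies a Carleson estimate.

Our last result concerns the Menger energy
\[
\mathcal E_p(\Sigma)=\int_{\Sigma^{n+2}}\bigg(\frac{\H^{n+1}(\Delta)}{(\diam\Delta)^{n+2}}\bigg)^pd\H^n(y_0)\cdots d\H^n(y_{n+1}),
\]
where $\Delta$ is the simplex with vertices $y_0,\dots,y_{n+1}$. David and Vellis \cite{DV} showed that compact LLC manifolds of finite energy are $C^{1,\alpha}$ if $p>n(n+2)$. They asked whether local quasisymmetric parametrizations exist at the critical exponent. They do.

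\begin{thm}\label{thm:menger}
Let $n\ge2$ and let $\Sigma\subset\R^N$ be a closed LLC topological $n$-manifold with $\mathcal E_{n(n+2)}(\Sigma)<\infty$. For every $s\in(0,1)$, each point of $\Sigma$ has a neighborhood which is $\eta_s$-quasisymmetric to an open subset of $\R^n$.
\end{thm}

We do not treat bilipschitz parametrizations, Reifenberg flat sets with large Ahlfors constant, or intrinsic versions of Theorems \ref{thm:sharp} and \ref{thm:cassc}.

The example in Theorem \ref{thm:point} follows the scheme of \cite{S2,PV}, in which longer and longer finite stages of a self-similar construction accumulate at a point. We use one tube per generation instead of two: the Whitehead tube if $n=3$, as in \cite{S2,HW}, and a contractible manifold of Mazur or Newman if $n\ge4$.

Most of the work lies in Theorem \ref{thm:flat} below, from which the three positive results follow. We build a map scale by scale and control a scalar distortion $\psi(df)$. Passing to a finer scale increases the distortion. The Carleson condition bounds the total increase on average, but not pointwise. Where the matrix $D\psi(df)$ is invertible, we solve a divergence equation to move distortion away, in advance, from the places where it is going to accumulate. Where it is singular, a corrugation in the style of Nash \cite{Na} lowers the distortion outright. The second step rests on the phenomenon, discovered by Iwaniec \cite{I} for the linear dilatation, that distortion functions in dimensions $n\ge3$ may fail to be rank-one convex.

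Section \ref{sec:pre} contains definitions and the statement of Theorem \ref{thm:flat}. Sections \ref{sec:psi} and \ref{sec:approx} prepare its proof, which is given in Section \ref{sec:param}. We deduce Theorems \ref{thm:sharp}--\ref{thm:menger} in Section \ref{sec:appl} and prove Theorem \ref{thm:point} in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Quasiconformal maps}
Subsets of $\R^N$ carry the Euclidean distance unless stated otherwise. An embedding $f$ is \emph{$\eta$-quasisymmetric} if
\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)
\]
for all distinct $x,y,z$. Quasiconformality is meant in the metric sense, as in \cite{PV}. A set $\Sigma$ is \emph{Ahlfors $n$-regular} if $\H^n(\Sigma\cap B(x,r))\approx r^n$ for $x\in\Sigma$ and $r\le\diam\Sigma$. It is \emph{LLC} if $\Sigma\cap B(x,r)$ contracts in $\Sigma\cap B(x,Cr)$ for $r\le(\diam\Sigma)/C$.

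An Ahlfors $n$-regular LLC $n$-sphere supports a weak $(1,1)$-Poincar\'e inequality \cite[Theorem B.10]{S3}, and a quasiconformal homeomorphism from it onto $\S^n$ is quasisymmetric \cite[Theorems 4.9 and 5.7]{HK}. We also need Gehring's Schoenflies theorem \cite{G}: if $h$ is a quasiconformal embedding of a neighborhood of $\S^{n-1}\subset\R^n$ into $\S^n$, then $h|\S^{n-1}$ extends to a quasiconformal homeomorphism $\R^n\cup\{\infty\}\to\S^n$.

\subsection{Flat sets}
For a closed set $\Sigma\subset\R^N$ and $x\in\Sigma$ let
\begin{align*}
\beta_\infty(x,r)&=\inf_P\sup_{y\in\Sigma\cap B(x,r)}\frac{\dist(y,P)}r,\\
\beta_1(x,r)&=\inf_P\frac1{r^n}\int_{\Sigma\cap B(x,r)}\frac{\dist(y,P)}r\,d\H^n(y),
\end{align*}
where $P$ runs over affine $n$-planes, and let $\beta=\min\{\beta_1,\beta_\infty\}$. We say that $\Sigma$ is \emph{$(\e,R)$-flat} if the following hold for all $x\in\Sigma$ and $0<r\le R$.
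\begin{itemize}
\item[(F1)] (Reifenberg flatness.) There is an $n$-plane $P\ni x$ such that $\Sigma\cap B(x,r)$ lies within $\e r$ of $P$, and $P\cap B(x,r)$ lies within $\e r$ of $\Sigma$.
\item[(F2)] If $X_l$ is a $2^{-l}r$-separated subset of $\Sigma\cap B(x,r)$ for each $l\ge0$, then
\[
\sum_{l\ge0}\sum_{y\in X_l}\beta(y,2^{-l}r)^2(2^{-l}r)^n\le\e^2r^n.
\]
\end{itemize}
For small $\e$, condition (F1) implies that $\Sigma$ is a topological $n$-manifold and that $\H^n(\Sigma\cap B(x,r))\ge c(n,N)r^n$ for $r\le R$; see \cite[Theorem 1.1 and Lemma 13.6]{DT}.

\begin{thm}\label{thm:flat}
For $2\le n<N$ and $s\in(0,1)$ there exists $\e>0$ with the following property. If $\Sigma\subset\R^N$ is $(\e,R)$-flat and $x\in\Sigma$, then there is an $\eta_s$-quasisymmetric embedding $\Sigma\cap B(x,2^{-13}R)\to\R^n$.
\end{thm}

\section{A distortion function}\label{sec:psi}

Fix $\kappa\in(0,1/10)$. For an invertible $n\times n$ matrix $A$ define
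\[
\psi(A)=\kappa^{-4}\min_{t>0}\tr\,(tA^TA-I)^4 .
\]
This function is locally Lipschitz. It is unchanged if $A$ is multiplied by a non-zero scalar, or by orthogonal matrices on either side. The expression being minimized is strictly convex in $t$, and the implicit function theorem shows that $\psi$ is smooth where it is positive. If $\psi(A)\le2$, then the ratio of any two singular values of $A$ is at most $1+2\kappa$.

We write $|A|$ for the operator norm and $a\otimes\xi=a\xi^T$. We regard $D\psi(A)$ as a matrix by means of the Hilbert--Schmidt product. Consider the compact sets
\[
\cK=\{A:|A|=1,\ \tfrac12\le\psi(A)\le2\},\qquad\cD=\{A\in\cK:\det D\psi(A)=0\}.
\]

\begin{lem}\label{lem:rank}
For each $A\in\cD$ there are $a,\xi\in\R^n$ such that
\[
D\psi(A)\xi\ne0,\qquad\langle a,D\psi(A)\xi\rangle=0,\qquad D^2\psi(A)[a\otimes\xi,a\otimes\xi]<0 .
\]
\end{lem}

\begin{proof}
By invariance we may drop the normalization $|A|=1$ and assume that $A$ is positive diagonal and that the minimum is attained at $t=1$. Let $\Psi(A')=\tr(A'^TA'-I)^4$. Then $\kappa^4\psi\le\Psi$ with equality at $A$, so it suffices to prove the three assertions for $\Psi$.

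Write $A^TA-I=E=\mathrm{diag}(\mu_1,\dots,\mu_n)$, where $|\mu_i|<1$ and $E\neq0$. Minimality in $t$ gives $\sum_i\mu_i^3(1+\mu_i)=0$, so the $\mu_i$ take both signs. Since $D\Psi(A)=8AE^3$ is singular, some $\mu_i$ vanishes. We may thus assume that $\mu_1=0$ and $\mu_2>0>\mu_3$.

Put $p=A^Ta$ and $Y=p\otimes\xi+\xi\otimes p$. Replacing $A$ by $A+\sigma a\otimes\xi$ replaces $E$ by $E+\sigma Y+\sigma^2|a|^2\xi\otimes\xi$. Hence
\[
\Psi(A+\sigma a\otimes\xi)=\Psi(A)+8\sigma\sum_i\mu_i^3p_i\xi_i+\sigma^2Q+O(\sigma^3),
\]
where
\[
Q=4|a|^2\sum_i\mu_i^3\xi_i^2+2\sum_{i,j}(\mu_i^2+\mu_i\mu_j+\mu_j^2)Y_{ij}^2 .
\]
Let $w=|\mu_3|/2$ and define $u>0$ by $\mu_2^3u^2=|\mu_3|^3(1-w)$. For small $\rho>0$ take
\[
\xi=(1,\rho u,\rho,0,\dots,0),\qquad p=(1,-\rho u,-\rho(1-w),0,\dots,0).
\]
The term linear in $\sigma$ vanishes, and $E^3\xi\ne0$. Moreover $|a|^2=1+O(\rho^2)$, the coefficient of $Y_{11}^2$ is zero, $Y_{12}=0$, $Y_{13}=\rho w$, and $Y_{ij}=O(\rho^2)$ for $i,j\ge2$. Therefore
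\[
Q=4\rho^2(-|\mu_3|^3w+\mu_3^2w^2)+O(\rho^4)=-\rho^2\mu_3^4+O(\rho^4)<0.\qedhere
\]
\end{proof}

Let $B^n(r)$ denote the ball of radius $r$ about the origin of $\R^n$.

\begin{lem}\label{lem:corr}
There are $\gamma,\delta_0,C>0$, depending only on $n$ and $\kappa$, such that $\psi$ is smooth with bounded $C^3$ norm on the $3\gamma$-neighborhood of $\cK$ and the following holds. Given $\delta\in(0,\delta_0]$, $\tau>0$ and $M\ge1$, there exists $M'$ with this property. If $\dist(A,\cD)\le\gamma$, and $F\colon B^n(6)\to\R^n$ is smooth with $|DF-A|\le\gamma$ and $|D^2F|\le M$, then there is $u\in C_c^\infty(B^n(5);\R^n)$ with $\|u\|_{C^1}\le C\delta$, $|D^2u|\le M'$, and
\[
\psi(DF+Du)\le\psi(DF)+\tau-\tfrac12\delta^2\mathbf 1_{B^n(4)} .
\]
\end{lem}

\begin{proof}
Take a point of $\cD$ and vectors $a,\xi$ as in Lemma \ref{lem:rank}. For $G$ near this point, let $c(G)=D\psi(G)\xi/|D\psi(G)\xi|^2$. Let $a(G)$ be the projection of $a$ onto the orthogonal complement of $D\psi(G)\xi$, suitably rescaled. These are smooth functions of $G$ satisfying
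\[
D\psi(G)[c\otimes\xi]=1,\qquad D\psi(G)[a\otimes\xi]=0,\qquad D^2\psi(G)[a\otimes\xi,a\otimes\xi]=-4 .
\]
By compactness, if $\gamma$ is small, such data exist with uniform bounds on the $2\gamma$-ball about any $A$ with $\dist(A,\cD)\le\gamma$.

Fix a smooth $\chi\colon\R^n\to[0,1]$, supported in $B^n(5)$ and equal to $1$ on $B^n(4)$. Let $G$ be the mollification of $DF$ at a small scale $\rho$. With $\phi(z)=\lambda\langle\xi,z\rangle$, put
\[
u=\frac{\delta\chi\sin\phi}{\lambda}\,a(G)+\frac{\delta^2\chi^2\sin2\phi}{2\lambda}\,c(G).
\]
Up to an error of size $CM\rho+C(M,\rho)/\lambda$, the derivative $Du$ equals
\[
H=\delta\chi\cos\phi\;a(DF)\otimes\xi+\delta^2\chi^2\cos2\phi\;c(DF)\otimes\xi .
\]
By Taylor's formula,
\[
\psi(DF+H)-\psi(DF)=\delta^2\chi^2(\cos2\phi-2\cos^2\phi)+O(\delta^3\chi^3)\le-\tfrac12\delta^2\chi^2
\]
if $\delta_0$ is small. It remains to choose $\rho$ small and then $\lambda$ large, in terms of $\delta$, $\tau$ and $M$.
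\end{proof}

\section{Approximating manifolds and Carleson estimates}\label{sec:approx}

In this section and the next, $\Sigma$ is $(\e,2^{11})$-flat and contains $0$. Let $\Lambda\ge2^{10}$ be a power of $2$ and let $r_k=\Lambda^{-k}$, $k\ge0$. Constants $C,c$ depend only on $n,N,\kappa$, while $C_\Lambda$ may also depend on $\Lambda$. \emph{The number $\e$ is chosen last}, so $C_\Lambda\e$ is as small as we wish.

\subsection{The manifolds}
Let $\{x_i\}_{i\in I_k}$ be a maximal $r_k$-separated subset of $\Sigma$ containing $0$, the index sets being disjoint. For $i\in I_k$ put $a_i=\beta(x_i,2^{10}r_k)^2\le\e^2$. Splitting each net into boundedly many sparser ones, we obtain from (F2) that
\begin{equation}\label{eq:carl}
\sum_{l\ge k}\ \sum_{i\in I_l,\ |x_i-x|\le100r_k}a_ir_l^n\le C\e^2r_k^n\qquad(x\in\Sigma).
\end{equation}
Let $U_k$ be the open $r_k$-neighborhood of $\Sigma$. Fix a smooth partition of unity $(\theta_i)_{i\in I_k}$ on $U_k$ such that $\theta_i$ is supported in $B(x_i,3r_k)$, $\theta_i\ge c$ on $B(x_i,r_k)$, and $|D^m\theta_i|\le C_mr_k^{-m}$.

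\begin{lem}\label{lem:mfd}
There are properly embedded smooth $n$-manifolds $\Sigma_k$, within Hausdorff distance $C_\Lambda\e r_k$ of $\Sigma$, with the following properties.
\begin{itemize}
\item[(a)] For $i\in I_k$, both $\Sigma_k$ and $\Sigma_{k+1}$ coincide in $B(x_i,300r_k)$ with graphs over a plane $P_i^*$. After dilation by $1/r_k$, the two functions have $C^{n+6}$ norm at most $C_\Lambda a_i^{1/2}$.
\item[(b)] The nearest point projection $p_k\colon\Sigma_{k+1}\to\Sigma_k$ is a diffeomorphism. In the dilated graph coordinates of {\rm(a)} it differs from the identity by at most $C_\Lambda a_i$ in $C^{n+4}$.
\end{itemize}
\end{lem}

\begin{proof}
For $i\in I_k$ let $P_i$ and $P_i^*$ be planes realizing $\beta(x_i,r_k)$ and $\beta(x_i,2^{10}r_k)$. Suppose that $j\in I_l$, $l\in\{k,k+1\}$, and $|x_j-x_i|\le500r_k$. Then $\beta(x_j,r_l)\le C_\Lambda a_i^{1/2}$. By (F1) there are $n+1$ balls of radius $cr_l$ in $B(x_j,r_l)$, centered on $\Sigma$, such that any choice of one point from each is uniformly affinely independent. By the lower mass bound and Chebyshev's inequality, each ball contains a point within $C_\Lambda a_i^{1/2}r_k$ of both $P_j$ and $P_i^*$. Hence these planes are $C_\Lambda a_i^{1/2}r_k$-close in $B(x_i,600r_k)$. The same argument shows that $P_i^*$ is $C\e r_k$-close there to the plane given by (F1).

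We define $\Sigma_k$ as a zero set, in the manner of \cite{FMN}. Let $\nu_j(y)$ be $y$ minus its projection to $P_j$, and let $\pi_j$ be the linear part of $\nu_j$. For $y\in U_k$ let $\Pi(y)$ be the spectral projection of $\sum_{j\in I_k}\theta_j(y)\pi_j$ for the eigenvalues larger than $1/2$. Set
\[
\Sigma_k=\Big\{y\in U_k:\ \Pi(y)\sum_{j\in I_k}\theta_j(y)\nu_j(y)=0\Big\}.
\]
Define $\nu_i^*,\pi_i^*$ from $P_i^*$ in the same way. In $B(x_i,400r_k)$, after dilation, the maps defining $\Sigma_k$ and $\Sigma_{k+1}$ differ from $\nu_i^*$ by at most $C_\Lambda a_i^{1/2}$ in $C^{n+6}$. Since $\pi_i^*$ is injective on the range of $\Pi(y)$, we may compose these maps with $\pi_i^*$ without changing their zeros. The implicit function theorem gives (a).

If $\Sigma_k$ and $\Sigma_{k+1}$ are the graphs of $v$ and $w$, then $p_k$ is the map $z\mapsto z'$ determined by $z'=z+Dv(z')^T(w(z)-v(z'))$. The last term is quadratic in $(v,w)$, and (b) follows.
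\end{proof}

For $i\in I_k$, the \emph{chart at $i$} is the projection of $\Sigma_k$ to $P_i^*\cong\R^n$, dilated by $1/r_k$ and centered at the projection of $x_i$. We use it on $B^n(200)$. When passing from level $k$ to level $k+1$, we identify $\Sigma_{k+1}$ with $\Sigma_k$ by $p_k$. The induced Riemannian metrics $g_k$ and $g_{k+1}$ then live on one manifold, and in the chart at $i$,
\begin{equation}\label{eq:metric}
\|r_k^{-2}g_k-I\|_{C^2}+\|r_k^{-2}g_{k+1}-I\|_{C^2}\le C_\Lambda a_i .
\end{equation}
It is important that the right side is quadratic in $\beta$.

\subsection{A reserve for future errors}
For $i\in I_k$ and $j\in I_{k+1}$ set
\[
m_i=\int\theta_i\,d\mathrm{vol}_{g_k},\qquad m_i'=\int\theta_i\,d\mathrm{vol}_{g_{k+1}},\qquad m_{ij}=\int\theta_i\theta_j\,d\mathrm{vol}_{g_{k+1}}.
\]
Then $\sum_jm_{ij}=m_i'$, $\sum_im_{ij}=m_j$, $m_i\approx r_k^n$, and $|m_i/m_i'-1|\le C_\Lambda a_i$. Given numbers $b_j$, denote their local mean and variance by
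\[
\bar b_i=\sum_j\frac{m_{ij}}{m_i'}\,b_j,\qquad v_i=\sum_j\frac{m_{ij}}{m_i'}\,(b_j-\bar b_i)^2 .
\]

\begin{lem}\label{lem:reserve}
Let $L\ge1$, and let $\e$ be small in terms of $\Lambda$ and $L$. There are numbers $b_i\in[0,\e]$ such that, for all $k$ and $i\in I_k$,
\begin{equation}\label{eq:rec}
b_i=\bar b_i+\alpha_i,\qquad\text{where}\quad\alpha_i=L\sum_{i'\in I_k,\ |x_{i'}-x_i|\le30r_k}(a_{i'}+v_{i'}).
\end{equation}
\end{lem}

\begin{proof}
Fix $K$, put $b_j=0$ on $I_K$, and define $b_i$ on the coarser levels by \eqref{eq:rec}. It suffices to prove that $b_i\le\e$ for every $K$. Indeed, each equation involves finitely many unknowns, so a diagonal limit as $K\to\infty$ then proves the lemma.

Suppose that the bound holds on all levels $l>k$. On the levels $l\ge k$ we then have $v_i\le\e^2$, $\alpha_i\le CL\e^2\le\e$, and $b_i\le2\e$. We use the Bellman function $G(t)=t+t^2/\e$. It satisfies $G'\le5$ on $[0,2\e]$ and
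\begin{equation}\label{eq:var}
m_i'\big(G(\bar b_i)+v_i/\e\big)=\sum_jm_{ij}G(b_j).
\end{equation}
Fix $i_0\in I_k$, and let $R_k=0$ and $R_{l+1}=R_l+40r_l$. Let $J_l$ and $J_l^+$ consist of those $i\in I_l$ for which $|x_i-x_{i_0}|$ is at most $R_l$ and $R_l+30r_l$, respectively. Put $S_l=\sum_{i\in J_l}m_iG(b_i)$. For $k\le l<K$ and $\e$ small,
\begin{align*}
S_l&\le\sum_{i\in J_l}m_i'G(\bar b_i)+CL\sum_{i\in J_l^+}m_i'(a_i+v_i)\\
&\le\sum_{i\in J_l^+}m_i'\big(G(\bar b_i)+v_i/\e\big)+CL\sum_{i\in J_l^+}a_ir_l^n
\ \le\ S_{l+1}+CL\sum_{i\in J_l^+}a_ir_l^n .
\end{align*}
The last step uses \eqref{eq:var} and the fact that $j\in J_{l+1}$ whenever $i\in J_l^+$ and $m_{ij}>0$. Since $S_K=0$, \eqref{eq:carl} gives $m_{i_0}b_{i_0}\le S_k\le CL\e^2r_k^n$. Hence $b_{i_0}\le CL\e^2\le\e$.
\end{proof}

Define $\cB_k=\sum_{i\in I_k}b_i\theta_i$ on $\Sigma_k$, and $h_i=\theta_i(\bar b_i-\cB_{k+1})$ for $i\in I_k$. Then $0\le\cB_k\le\e$, $|h_i|\le\e\theta_i$, and
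\begin{equation}\label{eq:B}
\cB_{k+1}=\cB_k-\sum_{i\in I_k}h_i-\sum_{i\in I_k}\alpha_i\theta_i,\qquad\int h_i\,d\mathrm{vol}_{g_{k+1}}=0 .
\end{equation}
In the chart at $i$, the interpolation inequality $\|F\|_{C^2}\le C\|F\|_{L^1}^{1/2}\|F\|_{C^{n+4}}^{1/2}$ gives $\|\theta_i\theta_j\|_{C^2}\le C_\Lambda(m_{ij}/m_i')^{1/2}$. Since $h_i=\sum_j(\bar b_i-b_j)\theta_i\theta_j$ has at most $C_\Lambda$ non-zero terms,
\begin{equation}\label{eq:h}
\|h_i\|_{C^2}\le C_\Lambda v_i^{1/2}.
\end{equation}

\section{Parametrization of flat sets}\label{sec:param}

We prove Theorem \ref{thm:flat}, normalized so that $x=0$ and $R=2^{11}$. After $\kappa$, the parameters are fixed in the order
\[
\delta,\quad\zeta,\quad\tau,\quad M,\quad\Lambda,\quad L,\quad\e,
\]
each depending only on the earlier ones and on $n,N,\kappa$. We always take $\delta$ small, and $\zeta,\e\le\delta^2/4$. None of the constants $C,C_\Lambda$ below depends on $L$.

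\subsection{The induction hypothesis}
Let $D_k=\Sigma_k\cap B(0,1+100r_k)$. We construct smooth immersions $f_k\colon D_k\to\R^n$. Using the metric $g_k$ and its covariant Hessian, define $\psi(df_k)$ and
\[
\omega_k=r_k\frac{|\nabla^2f_k|}{|df_k|},\qquad\Omega_k(y)=\sup\{\omega_k(y'):y'\in D_k,\ |y'-y|\le20r_k\}.
\]
The induction hypothesis is
\begin{equation}\label{eq:IH}
\omega_k\le\zeta\qquad\text{and}\qquad\psi(df_k)+\cB_k+\Omega_k^2\le1\qquad\text{on }D_k.
\end{equation}
By \eqref{eq:metric}, it holds for $k=0$ if $f_0$ is the chart at the net point $0$. Assume that it holds for $k$.

Call $i\in I_k$ \emph{active} if $|x_i|\le1+50r_k$. For such $i$, let $A_i=Df_k(0)$ in the chart at $i$, and let $\hat A_i=A_i/|A_i|$. Integrating along segments and using \eqref{eq:metric}, we get
\begin{equation}\label{eq:osc}
|Df_k-A_i|+|D^2f_k|\le(C\Omega_k+C_\Lambda a_i)|A_i|\qquad\text{on }B^n(8).
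\end{equation}
An active index is \emph{slack} if $\psi(A_i)<1/2$. Otherwise $\hat A_i\in\cK$, and we call $i$ \emph{degenerate} if $\dist(\hat A_i,\cD)\le\gamma$ and \emph{regular} if not. Slack and degenerate indices are called \emph{free}. By compactness, $|D\psi(\hat A_i)^{-1}|\le C$ for regular $i$.

Say that $i\in I_k$ is \emph{near} a point $y$ if $|x_i-y|\le20r_k$, and put
\[
E(y)=\sum_{i\text{ near }y}(a_i+v_i)\le C\e^2 .
\]
By \eqref{eq:rec} we have $\sum_i\alpha_i\theta_i\ge LE$. All indices near a point of $D_{k+1}$ are active.

\subsection{Spreading the gain}
The corrugations will produce a gain at degenerate indices, but also small errors around them. To absorb these errors we pass part of the gain on to the regular indices.

Join two active indices by an edge if $|x_i-x_{i'}|\le3r_k$, and let $d(i)\in[0,\infty]$ be the graph distance from $i$ to the set of free indices. For a constant $q=q(n,N)\in(0,1)$ fixed below, put
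\[
t_i=q^{d(i)},\qquad t=\sum_{i\text{ active}}t_i\theta_i\le1,\qquad\Theta=\sum_{i\text{ free}}\theta_i,
\]
where $q^\infty=0$. By (F1), any two indices near $y\in D_{k+1}$ are joined by a path with at most $100$ edges. Therefore
\begin{equation}\label{eq:t}
q^{100}t_i\le t(y)\le q^{-100}t_i\qquad\text{if $i$ is near }y\in D_{k+1}.
\end{equation}
For regular $i$ with $d(i)<\infty$, choose a neighbor $i^*$ with $d(i^*)=d(i)-1$ and set
\[
h_i'=\zeta t_i\Big(\frac{m_i'}{m_{i^*}'}\theta_{i^*}-\theta_i\Big).
\]
For the other regular indices set $h_i'=0$. Each $h'_i$ has integral zero for $g_{k+1}$, and $\|h_i'\|_{C^2}\le C\zeta t_i$ in the chart at $i$. The graph has bounded degree and $t_i=qt_{i^*}$, so the positive terms add up to at most $C(n,N)q\zeta t$. We fix $q$ so small that
\begin{equation}\label{eq:tail}
\sum_{i\text{ regular}}h_i'\le-\tfrac12\zeta t+\zeta\Theta .
\end{equation}

\subsection{The linear correction}
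Let $i$ be regular, and let $J_i$ be the volume density of $r_k^{-2}g_{k+1}$ in the chart at $i$. The function $J_i(h_i+h_i')$ is supported in $B^n(7)$ and has Lebesgue integral zero. Bogovski\u\i's operator inverts the divergence on such functions. It preserves smoothness and compact support in the ball, and it is bounded from $W_0^{2,p}$ to $W_0^{3,p}$ for $1<p<\infty$ \cite[Section III.3]{Ga}. Taking $p>n$ and using \eqref{eq:h}, we find $V_i\in C_c^\infty(B^n(7);\R^n)$ with
\begin{equation}\label{eq:V}
\Div V_i=J_i(h_i+h_i'),\qquad\|V_i\|_{C^2}\le C_\Lambda v_i^{1/2}+C\zeta t_i .
\end{equation}
Put
\[
u_i=|A_i|\,D\psi(\hat A_i)^{-T}V_i,\qquad f'=f_k+\sum_{i\text{ regular}}u_i .
\]
Since $\psi$ is homogeneous of degree zero, $D\psi(A_i)[Du_i]=\Div V_i$.

Let $y\in D_{k+1}$ and $w=C_\Lambda E(y)^{1/2}+C\zeta t(y)$. By \eqref{eq:t} and \eqref{eq:V}, $\|V_i\|_{C^2}\le w$ for all regular $i$ near $y$. If $y$ lies in the support of some $u_i$, then $df_k(y)$ is, up to a scalar, close to $\cK$, and we may apply Taylor's formula. By \eqref{eq:metric} and \eqref{eq:osc},
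\[
\Big|\psi(df')-\psi(df_k)-\sum_{i\text{ regular}}(h_i+h_i')\Big|\le C(\Omega_k+C_\Lambda E+w)\,w
\]
at $y$. At all other points the left side is zero. Since $\Omega_k\le\zeta$ and $t\le1$, the right side is at most $\frac12\Omega_k^2+C_\Lambda E+C\zeta^2t$. Choosing $\zeta$ small, we obtain on $D_{k+1}$
\begin{equation}\label{eq:lin}
\psi(df')\le\psi(df_k)+\sum_{i\text{ regular}}(h_i+h_i')+\tfrac12\Omega_k^2+C_\Lambda E+\tfrac18\zeta t .
\end{equation}
Here and in the next subsection, $\psi$ is computed with the metric $g_k$.

\subsection{The corrugations}
Split the degenerate indices into $N_0=N_0(n,N)$ classes, each of which is $20r_k$-separated. Starting from $f'$, treat the classes in turn. For each $i$ in the current class, apply Lemma \ref{lem:corr} in the chart at $i$, with $A=\hat A_i$ and with $F$ equal to the current map divided by $|A_i|$. Then add $|A_i|u$ to the current map. We take $\tau=\zeta q^{100}/(16N_0)$.

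We check the hypotheses of the lemma. At every stage,
\[
|DF-\hat A_i|\le C\zeta+C_\Lambda\e+CN_0\delta\le\gamma
\]
if $\delta$ is small. At the first stage $|D^2F|\le C\zeta+C_\Lambda\e\le1$. The transition maps between charts are bounded in $C^2$ by $C$. Thus a bound $M_m$ for the second derivatives before a stage gives the bound $C(M_m+M_m')$ after it. The final bound $M$ depends on $\delta$ and $\tau$, but \emph{not on $\Lambda$}.

Let $f''$ be the resulting map. In the chart at any active $i$,
\begin{equation}\label{eq:inc}
\|f''-f_k\|_{C^1(B^n(8))}\le C\delta|A_i| .
\end{equation}
At each stage, computing $\psi$ with $g_k$ instead of the Euclidean metric of the chart causes an error of at most $C_\Lambda\e^2\le\tau$. By \eqref{eq:t}, $t\ge q^{100}$ at the points of $D_{k+1}$ where the map has been changed. Hence, on $D_{k+1}$,
\begin{equation}\label{eq:cor}
\psi(df'')\le\psi(df')+\tfrac18\zeta t-\tfrac12\delta^2\chi,
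\end{equation}
where $\chi$ is the indicator of the union of the supports of the $\theta_i$ with $i$ degenerate.

\subsection{Completion of the induction}
Define $f_{k+1}=f''\circ p_k$ on $D_{k+1}$. It is an immersion by \eqref{eq:osc} and \eqref{eq:inc}. By \eqref{eq:metric}, replacing $g_k$ by $g_{k+1}$ changes $\psi(df'')$ by at most $C_\Lambda E$.

The definition of $\omega_{k+1}$ contains the factor $r_{k+1}=r_k/\Lambda$, and $\Omega_{k+1}(y)$ involves only points within $r_k$ of $y$. So \eqref{eq:metric}, \eqref{eq:t}, \eqref{eq:V} and the bound $M$ give
\[
\Omega_{k+1}\le C\Lambda^{-1}(\Omega_k+Mt)+C_\Lambda E^{1/2}.
\]
We now fix $\Lambda$ so large that, for small $\e$, this implies
\begin{equation}\label{eq:Om}
\Omega_{k+1}\le\zeta\qquad\text{and}\qquad\Omega_{k+1}^2\le\tfrac12\Omega_k^2+\tfrac14\zeta t+C_\Lambda E .
\end{equation}
In particular, the first half of \eqref{eq:IH} holds for $k+1$.

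Add \eqref{eq:B}, \eqref{eq:lin}, \eqref{eq:cor} and \eqref{eq:Om}. The terms $h_i$ with $i$ regular cancel, and those with $i$ free contribute at most $\e\Theta$. By \eqref{eq:tail}, the multiples of $\zeta t$ cancel as well. This leaves
\begin{align*}
\psi(df_{k+1})+\cB_{k+1}+\Omega_{k+1}^2\le{}&\psi(df_k)+\cB_k+\Omega_k^2\\
&-(L-C_\Lambda)E+(\e+\zeta)\Theta-\tfrac12\delta^2\chi .
\end{align*}
Fix $L\ge C_\Lambda$, and let $y\in D_{k+1}$. If $\theta_i(y)=0$ for all slack $i$, then $\Theta(y)\le\chi(y)$. Since $\e+\zeta\le\delta^2/2$, the right side is then at most $1$.

If instead $\theta_i(y)>0$ for a slack $i$, then \eqref{eq:osc} and \eqref{eq:inc} give $\psi(df_{k+1}(y))\le\frac12+C\delta\le\frac34$, while $\cB_{k+1}+\Omega_{k+1}^2\le\e+\zeta^2\le\frac14$. This proves \eqref{eq:IH} for $k+1$.

\subsection{The limit map}
We may assume that $\delta$ was chosen so small that the relative errors in \eqref{eq:osc} and \eqref{eq:inc} are at most $\kappa$. In this subsection the constants in $O(\kappa)$ are absolute, and $\kappa$ is small.

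For $x\in\Sigma\cap B(0,1/4)$ let $x^k$ be the nearest point of $\Sigma_k$, and let $\ell_k(x)=|df_k(x^k)|$. By \eqref{eq:osc} and \eqref{eq:inc},
\[
\ell_{k+1}(x)=e^{O(\kappa)}\ell_k(x),\qquad|f_{k+1}(x^{k+1})-f_k(x^k)|=O(\kappa)\,\ell_k(x)r_k .
\]
So $f(x)=\lim_kf_k(x^k)$ exists, and $|f(x)-f_{k+1}(x^{k+1})|=O(\kappa)\ell_k(x)r_{k+1}$.

Suppose that $x,y\in\Sigma\cap B(0,1/4)$ and $r_{k+1}<|x-y|\le r_k$. Choose $i\in I_k$ with $|x_i-x|\le r_k$. In the chart at $i$, the derivative of $f_{k+1}$ is within $O(\kappa)|A_i|$ of $A_i$ on the segment from $x^{k+1}$ to $y^{k+1}$. The singular values of $A_i$, as well as $r_k\ell_k(x)$ and $r_k\ell_k(y)$, are all $e^{O(\kappa)}|A_i|$. It follows that
\[
|f(x)-f(y)|=e^{O(\kappa)}\ell_k(x)|x-y| .
\]
If also $r_{l+1}<|x-z|\le r_l$ and $\lambda=|x-y|/|x-z|$, then $|k-l|\le1+|\log\lambda|$. Therefore
\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\lambda\,e^{O(\kappa)(1+|\log\lambda|)}\le\eta_s(\lambda),
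\]
provided that $\kappa$ is small in terms of $s$. Theorem \ref{thm:flat} is proved.\qed

\section{Proofs of Theorems \ref{thm:sharp}--\ref{thm:menger}}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:cassc}]
By the lower mass bound, $\Sigma$ is Ahlfors regular with a dimensional constant. A theorem of Jeznach \cite[Theorem 1.9, (E)$\Rightarrow$(C)]{J} then gives, for small $\e$ and some $\theta=\theta(n,N)>0$,
\[
\int_0^r\int_{\Sigma\cap B(x,r)}\alpha(y,\rho)^2\,d\H^n(y)\frac{d\rho}\rho\le C\e^\theta r^n\qquad(x\in\Sigma,\ r>0).
\]
Here $\alpha$ denotes Tolsa's coefficients, which satisfy $\beta_1(y,\rho)\le C\alpha(y,2\rho)$ by \cite[Lemma 3.2]{To}. Also $\beta_1(y,\rho)\le C\beta_1(z,\rho')$ whenever $|z-y|\le\rho/2$ and $2\rho\le\rho'\le4\rho$. Hence $\Sigma$ is $(C\e^{\theta/2}+\e,R)$-flat for every $R$.

Theorem \ref{thm:flat} gives $\eta_s$-quasisymmetric embeddings of arbitrarily large balls of $\Sigma$. After normalization at two points, a subsequence converges to an $\eta_s$-quasisymmetric embedding $\Sigma\to\R^n$. This map is proper, so its image is closed. The image is open by invariance of domain, and hence it is $\R^n$.
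\end{proof}

The other two theorems use the following criterion.

\begin{lem}\label{lem:crit}
Let $\Sigma\subset\R^N$ be a closed LLC $n$-manifold. Suppose that, for some $q>2$,
\[
\sigma(\rho):=\sup_X\sum_{y\in X}\beta_\infty(y,\rho)^q\to0\qquad\text{as }\rho\to0,
\]
where $X$ runs over the $\rho$-separated subsets of $\Sigma$. Then for each $\e>0$ there is $R>0$ such that $\Sigma$ is $(\e,R)$-flat.
\end{lem}

\begin{proof}
On a closed LLC manifold, (F1) holds in all sufficiently small balls $B(x,r)$ with constant $C\beta_\infty(x,2r)$ \cite[Theorem 1.3]{DV}. So (F1) holds with any prescribed constant if $R$ is small. Iterating (F1), we see that for small $R$ the sets $X_l$ in (F2) have at most $C2^{l(n+n/q)}$ points. By H\"older's inequality,
\[
\sum_{y\in X_l}\beta_\infty(y,2^{-l}r)^2(2^{-l}r)^n\le C\sigma(2^{-l}r)^{2/q}\,2^{-ln/q}r^n .
\]
Summing over $l$ gives (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
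Let $\pi(z)$ be the orthogonal projection onto the normal space at $z\ne x_0$. Then $\pi$ is bounded, $|\nabla\pi|\le C|\II|$, and $\II$ is integrable by \eqref{eq:weak}. Cutting off near $x_0$, we see that the Poincar\'e inequality applies to $\pi$. For $y\in\Sigma$ and small $\rho$ put
\[
m(y)=\rho^{1-n}\int_{\Sigma\cap B(y,C'\rho)}|\II|\,d\H^n,
\]
where $C'$ is a large constant. By the Poincar\'e inequality, there is a projection $\pi_0$ of rank $N-n$ for which $|\pi-\pi_0|$ has mean at most $Cm(y)$ on a large multiple of $B(y,2\rho)$. The tangential derivative of $z\mapsto\pi_0z$ is bounded by $|\pi-\pi_0|$. A second application of the Poincar\'e inequality gives $\beta_1(y,2\rho)\le Cm(y)$. By Ahlfors regularity,
\[
\beta_\infty(y,\rho)^{n+1}\le C\beta_1(y,2\rho)\le Cm(y).
\]

Write $m=m'+m''$, corresponding to the sets where $|\II|\le1/\rho$ and $|\II|>1/\rho$. For a $\rho$-separated set $X$, H\"older's inequality and bounded overlap give
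\[
\sum_{y\in X}m'(y)^{2n}\le C\rho^n\int_{\{|\II|\le1/\rho\}}|\II|^{2n},\qquad\sum_{y\in X}m''(y)\le C\rho^{1-n}\int_{\{|\II|>1/\rho\}}|\II| .
\]
Both right sides tend to zero with $\rho$, by \eqref{eq:weak} and the layer cake formula. So Lemma \ref{lem:crit} applies with $q=2n(n+1)$. By Theorem \ref{thm:flat}, there is a quasisymmetric homeomorphism $f$ from a neighborhood of $x_0$ onto $B^n(2)$ with $f(x_0)=0$.

Let $h\colon\Sigma\to\S^n$ be a homeomorphism which is a diffeomorphism off $x_0$, and let $D=f^{-1}(\overline{B^n(1)})$. The map $h\circ f^{-1}$ is quasiconformal near $\S^{n-1}$. By Gehring's theorem it agrees on $\S^{n-1}$ with a quasiconformal homeomorphism $G\colon\R^n\cup\{\infty\}\to\S^n$. Precomposing with the inversion if necessary, we have $G(f(D))=h(D)$. The map equal to $G\circ f$ on $D$ and to $h$ elsewhere is a homeomorphism $\Sigma\to\S^n$. It is quasiconformal because round spheres are removable, and hence it is quasisymmetric.
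\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:menger}]
A closed, doubling, LLC $n$-manifold satisfies $\H^n(B(y,\rho))\ge c\rho^n$ for small $\rho$ \cite{Ki}. We bound $\beta_\infty$ by the energy, following the idea of Kolasi\'nski \cite{Ko}.

Let $p=n(n+2)$ and $b=\beta_\infty(y,\rho)>0$. Choose successively $y_0,\dots,y_{n+1}\in\Sigma\cap B(y,\rho)$, each at distance at least $b\rho/2$ from the affine hull of the previous ones. Their simplex has volume at least $c(b\rho)^{n+1}$. This remains true, with a smaller $c$, if each vertex is moved by at most $cb^{n+1}\rho$. So the integrand of $\mathcal E_p$ is at least $(cb^{n+1}/\rho)^p$ on a set of tuples in $B(y,2\rho)$ of measure at least $(cb^{n+1}\rho)^p$. These tuples contribute at least $cb^{2(n+1)p}$ to the energy.

Take $q=2(n+1)p$. By bounded overlap, $\sigma(\rho)$ is at most a constant times the energy of the tuples of diameter at most $4\rho$. This tends to zero by dominated convergence. Lemma \ref{lem:crit} and Theorem \ref{thm:flat} complete the proof.
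\end{proof}

\section{Proof of Theorem \ref{thm:point}}\label{sec:proof}

We need a compact, connected, smooth domain $T\subset\R^n$ with connected boundary and $0\in\interior T$, and a diffeomorphism $\Phi$ of $\R^n$ isotopic to the identity, such that
\begin{itemize}
\item[(a)] $\Phi(T)\subset\interior T$, and $\Phi(T)$ contracts in $T$;
\item[(b)] $\partial T$ is not simply connected, the shell $T\setminus\interior\Phi(T)$ is connected, and both of its boundary components are $\pi_1$-injective in it.
\end{itemize}
If $n=3$, let $T$ be an unknotted solid torus and $\Phi(T)$ the Whitehead tube in $T$, which is also unknotted in $\R^3$. The shell is the exterior of the Whitehead link. This link is not split, so its exterior has incompressible boundary.

If $n\ge4$, let $T\subset\R^n$ be contractible with non-simply connected boundary, and let $\Phi$ push $T$ inward along a collar. For $n=4$ we take Mazur's manifold \cite{M}. For $n\ge5$ we take, following Newman \cite{N}, the closed complement in $\S^n$ of a smooth regular neighborhood of a finite acyclic $2$-complex with non-trivial fundamental group.

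\subsection{The metric}
Let $(H_s)_{0\le s\le1}$ be a smooth isotopy from the identity to $\Phi^{-1}$. Let $\tau\colon T\to[0,1]$ be smooth, equal to $0$ near $\partial T$ and to $1$ near $\Phi(T)$. Define
\[
\iota(x)=2^{-\tau(x)}\big(H_{\tau(x)}(x),1\big)\in\R^{n+1}.
\]
The last coordinate determines $\tau(x)$, so $\iota$ is a smooth embedding. Put
\[
W=\iota(T\setminus\interior\Phi(T)),\qquad T'=T\times\{1\},\qquad N_k=\bigcup_{0\le j<k}2^{-j}W .
\]
We have $\iota(x)=(x,1)$ near $\partial T$, and $\iota(\Phi(x))=\frac12(x,1)$ for $x$ near $T$. Hence the maps $2^{-j}\iota\circ\Phi^{-j}$ on the successive shells fit together to a smooth embedding of $T$ onto $N_k\cup2^{-k}T'$. It takes $\Phi^k(T)$ onto $2^{-k}T'$ and equals $x\mapsto(x,1)$ near $\partial T$.

Start with a smooth closed convex hypersurface $\Sigma^0\subset\{x_{n+1}\ge1\}$ which contains a neighborhood of $T'$ in $\{x_{n+1}=1\}$. Let $\sigma_1$ be the identity and $\rho_1=1$. Obtain $\Sigma^k$ from $\Sigma^{k-1}$ by replacing the flat piece $\sigma_k(T')$ with $\sigma_k(N_k\cup2^{-k}T')$. Here
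\[
\sigma_{k+1}(y)=\sigma_k(2^{-k}e_{n+1})+\rho_{k+1}(y-e_{n+1}),
\]
and $\rho_{k+1}$ is very small compared with $2^{-k}\rho_k$. Each new piece lies below the hyperplane of the piece it replaces, so $\Sigma^k$ is embedded. There is a diffeomorphism $\Sigma^{k-1}\to\Sigma^k$ which is the identity off $\sigma_k(T')$.

Choose $\rho_{k+1}$ so small that the preimage of $\sigma_{k+1}(T')$ in $\Sigma^0$ has diameter less than $1/k$. The compositions then converge to a homeomorphism from $\Sigma^0$ onto an almost smooth sphere $\Sigma$. It consists of an outer cap, the curved pieces $\sigma_k(2^{-j}W)$ for $0\le j<k$, the flat pieces
\[
F_k=\sigma_k(2^{-k}T')\setminus\sigma_{k+1}(\interior T\times\{1\}),
\]
and the singular point $x_0$. This point lies within $2\rho_{k+1}$ of $\sigma_k(2^{-k}e_{n+1})$.

On $\sigma_k(2^{-j}W)$ we have $|x-x_0|\approx2^{-j}\rho_k$. Comparing heights, we see that for small $c$ a ball $B(x,c|x-x_0|)$, $x\in\Sigma$, meets at most two pieces, and that these are adjacent. Up to similarity, only finitely many smooth configurations occur in such balls. So $\Sigma$ is a graph in $B(x,c|x-x_0|)$, with uniform $C^2$ bounds after rescaling. This gives (i). Summation over dyadic annuli about $x_0$ gives Ahlfors regularity.

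Each $x$ can be joined to $x_0$ through the successive pieces by a curve of length at most $C|x-x_0|$. Together with the graph description, this shows that $d$ is comparable to the Euclidean distance. The flat pieces contain arbitrarily small round spheres surrounding $x_0$, so a curve through $x_0$ can be diverted at arbitrarily small cost. Thus $d$ is the completion of the Riemannian distance.

For $0\le j\le k$, let $T_{k,j}$ be the closed region of $\Sigma$ which contains $x_0$ and is bounded by $\sigma_k(2^{-j}\partial T')$. There is a homeomorphism $T_{k,0}\to T$ taking each $T_{k,j}$ to $\Phi^j(T)$. Likewise, a round sphere in $F_k$ which surrounds the next block bounds a cell containing $x_0$. For small $r$, the set $\Sigma\cap B(x_0,r)$ lies either in such a cell or in some $T_{k,j}$, of diameter at most $Cr$. By (a), $T_{k,j}$ contracts in $T_{k,j-1}$ if $j\ge1$, and $T_{k,0}$ lies in a cell of comparable diameter. With the graph description, this proves that $\Sigma$ is LLC.

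Finally, $\int|\II|^n$ is scale invariant and vanishes on the flat pieces. The cap and the first $k$ blocks therefore contribute at most $Ck^2$. The $k$-th block meets $\Sigma\setminus B(x_0,r)$ only if $r\le C\rho_k$. We obtain (ii) by also requiring $\rho_k$, for $k\ge2$, to be so small that $\vartheta(r)\ge k^3$ for all $r\le C\rho_k$.

\subsection{Non-parametrizability}
Suppose that $f$ is a quasiconformal embedding of a neighborhood of $x_0$. We may assume that $f$ takes values in $\R^n$ and that $f(x_0)=0$. Let $k=2l$ be large, and let $j\in\{0,l\}$.

A curve joining $\partial T_{k,j}$ to $\partial T_{k,j+l}$ crosses a spherical shell about $x_0$ whose radii have ratio at least $c2^l$. By Ahlfors regularity, the curves that do so within the ring between these two boundaries have $n$-modulus at most $Cl^{1-n}$. The ring lies in the smooth part of $\Sigma$, so the image family has modulus at most $C'l^{1-n}$, with $C'$ independent of $l$.

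The set $f(T_{k,j+l})$ is a continuum containing $0$, and the complement of $f(\interior T_{k,j})$ is connected and unbounded. By the Loewner property of $\R^n$, for large $l$ their distance exceeds $3\diam f(T_{k,j+l})$. Hence there are closed round balls $B',B''$ centered at $0$ with
\[
f(T_{k,2l})\subset B''\subset f(\interior T_{k,l})\quad\text{and}\quad f(T_{k,l})\subset B'\subset f(\interior T_{k,0}).
\]
The shell $B'\setminus B''$ contains $f(\partial T_{k,l})$, and it is simply connected because $n\ge3$. So every loop in $\partial T_{k,l}$ contracts in $T_{k,0}\setminus\interior T_{k,2l}$.

On the other hand, this set is a chain of $2l$ copies of the shell in (b), glued along $\pi_1$-injective boundary components. By van Kampen's theorem, the non-trivial group $\pi_1(\partial T_{k,l})$ injects into its fundamental group. This contradiction proves (iii) and completes the proof of Theorem \ref{thm:point}.\qed

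\end{document}
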